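\documentclass{amsart}

\title{Ogus's conjecture in dimensions not divisible by sixteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand\themaintheorem{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\renewcommand\paragraph{\subsection{}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
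\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\qbar}{\bar{\mathbb{Q}}}
\newcommand{\zpbr}{\breve{\mathbb{Z}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field, none of whose geometrically simple factors has dimension divisible by $16$. We prove Ogus's conjecture for all powers of $A$: a de Rham class fixed by the crystalline Frobenius at almost all places is an absolute Hodge class. The Mumford--Tate conjecture is not assumed, and is not known in infinitely many of the dimensions covered.
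\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over a number field $K$. For almost every place $v\mid p$ of $K$, crystalline cohomology puts a semilinear Frobenius $\varphi_v$ on $H^\ast_\dR(A^n/K)\otimes_KK_v$.

\begin{definition}[\cite{Ogu82}]
A class $s\in H^{2r}_\dR(A^n/K)$ is \textit{absolutely Tate} when $\varphi_v(s)=p^rs$ for all but finitely many $v$.
\end{definition}

Ogus proved that the de Rham components of Hodge classes on abelian varieties are absolutely Tate. He conjectured the converse, see also \cite[Section~7.4]{And04}. The conjecture says that the Frobenius operators detect the Mumford--Tate group.

The problem has a natural place in the theory of Igusa stacks, which are now available for Shimura data of abelian type \cite{DvHKZ26}. Kim \cite{Kim25} showed that an Igusa stack amounts to a uniformization map $\Theta$, which moves a $p$-adic point along its local Shimura variety, and that $\Theta$ preserves Shimura subvarieties. An absolutely Tate class at a point $x$ cuts out a subspace of the local Shimura variety for almost every $p$. Ogus's conjecture is a converse to Kim's theorem: it predicts that these subspaces come from a single Shimura subdatum. Our proof studies the Hecke translates of $x$ that lie on them. We need $\Theta$ only on residue discs of Siegel varieties, where Serre--Tate theory provides it.

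Ogus proved his conjecture for CM abelian varieties and for products of elliptic curves. For endomorphisms it follows from the algebraization theorem of Bost \cite{Bos01}. Tang \cite{Tan18} studied classes satisfying an additional archimedean condition, and showed that they are Hodge in several cases where the Mumford--Tate conjecture is known or assumed. For the known cases of the latter, see \cite{Pin98}, \cite{Vas08}, \cite{Com19}.

\subsection{Statement of main theorems}

\begin{maintheorem}\label{Thm:A}
Let $A$ be an abelian variety over a number field, and assume that no simple factor of $A_{\qbar}$ has dimension divisible by $16$. Then every absolutely Tate class on a power of $A$ is the de Rham component of an absolute Hodge class.
\end{maintheorem}

In particular the conjecture holds for all products of abelian varieties of dimension at most $15$.

The hypothesis serves to exclude one kind of counterexample to the Mumford--Tate conjecture. Let $\fg_i$ be the simple ideals of the Mumford--Tate Lie algebra over $\qbar_\ell$, and let $\fm_i\subseteq\fg_i$ be the projection of the Lie algebra of the $\ell$-adic monodromy group. We say that $i$ is \textit{of spin type} at $\ell$ when $\fm_i\ne\fg_i$ and $\fm_i\cong\fso_n$ with $n\ge9$.

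\begin{maintheorem}\label{Thm:B}
The conclusion of Theorem~\ref{Thm:A} holds for every abelian variety over a number field that has no index of spin type at any prime.
\end{maintheorem}

\begin{remark}
We do not prove Ogus's conjecture in full. Remark~\ref{Rem:Spin} explains where the argument stops in the spin case.
\end{remark}

\subsection{Outline of the proof}
Let $\fh$ be the annihilator of an absolutely Tate class in the de Rham form of the Mumford--Tate Lie algebra, and let $\fh_i\subseteq\fg_i$ be its projections. The main point is to show that $\fh_i=\fg_i$. There are three steps.

We first prove that every $\fm_i$ is simple (Theorem~\ref{Thm:Simple}). Otherwise, after extending coefficients to a CM field, we find a Galois-stable set of Hecke translates of a power of $A$ whose reductions share an extra endomorphism. They lie on a proper overconvergent analytic subset. This produces a hypersurface of small degree through too many of them. It follows that, apart from spin type, $\fm_i\ne\fg_i$ only if $\fm_i=\fsl_n$ acts by an exterior power. We cannot exclude that case, which first arises in dimension $10$.

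Next we show that $\fh_i$ contains the crystalline realization of $\fm_i$. A priori an absolutely Tate class is invariant only under a decomposition group. What is needed is that the Hodge filtration is in sufficiently general position with respect to the Frobenius eigenspaces (Proposition~\ref{Prop:Slope}).

There remains the case $\fh_i=\fm_i=\fsl_n$. The $\fh_i$ then define a formal subvariety $\mathcal L$ of the Siegel variety, defined over $K$ and integral at almost all places. We form an interpolation determinant along its Hecke translates. Each Hecke prime $p$ makes the determinant smaller by a quantity proportional to $(\log p)/p$. We see this at the Gauss point of $\mathcal L$, which is ordinary whatever the reduction of $A$ is. Since $\sum(\log p)/p$ diverges, $\mathcal L$ must contain a branch of an algebraic variety, and this is impossible (Proposition~\ref{Prop:Leaf}).

Several ideas are borrowed. The action of self-isogenies on a residue disc is the local stabilizer principle of Chai and Oort \cite{CO09}, and the extension of coefficients is in the spirit of Borovoi's construction of canonical models. Jiang studied Hodge loci in tubes over function fields \cite{Jia}. Our auxiliary polynomials and zero estimate follow \cite{BP89} and \cite{Mas81}. Proposition~\ref{Prop:Slope} is a crystalline analogue of Waldschmidt's theorem \cite{Wal88}, and in rank two it is close to the local indecomposability results of \cite{Hid13}, \cite{Zha14}. The last step is an algebraization argument in the manner of \cite{Bos01}. Its gain resembles the secondary term in the height of Hecke orbits \cite{Aut03}.

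\subsection{Outline of paper}
Section~\ref{Sec:Prelim} collects known results, and Section~\ref{Sec:Interlude} contains two lemmas on polynomials. The first step occupies Sections~\ref{Sec:Orbits} and~\ref{Sec:Monodromy}, the second Section~\ref{Sec:Slope}, and the third Section~\ref{Sec:Leaf}. They are combined in Section~\ref{Sec:Proof}.

\subsection{Conventions and notations}
\begin{itemize}
\item Number fields lie in $\qbar\subset\C$, and we enlarge $K$ freely. A finite place comes with an embedding $\qbar\hookrightarrow\C_p$, and $\zpbr=W(\bar{\mathbb F}_p)$.
\item A \textit{form} is a homogeneous polynomial. For a form of degree $D$ we put $\|f(y)\|=|f(y)|/\max_i|y_i|^D$. We write $h$ for the absolute logarithmic Weil height.
\item The letter $C$ denotes a positive constant, which may change from line to line. The Rosati involution is $\dagger$.
\end{itemize}

\section{Preliminaries}\label{Sec:Prelim}

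\paragraph\label{Par:Facts}
Let $A/K$ be a polarized abelian variety. Write $V$, $V_\ell$, $V_\dR$ for its first homology, and $\Fil$ for the kernel of $V_\dR\to\Lie A$. Let $G$ be the Mumford--Tate group and $M_\ell$ the Zariski closure of the Galois image on $V_\ell$. Their Lie algebras are $\fg$ and $\fm$. For $K$ large enough the following hold.
\begin{enumerate}
\item Hodge tensors are absolutely Hodge \cite{Del82}, and their components correspond under the $p$-adic comparison isomorphisms \cite{Bla94}. Hence $M_\ell\subseteq G_{\Q_\ell}$, and the de Rham components cut out a $K$-form $G_\dR$ of $G$.
\item $M_\ell$ is reductive, with commutant $\End(A)\otimes\Q_\ell$ \cite{Fal83}.
\item The groups $M_\ell$ are connected and have the same rank. For a set of places of density one, the Frobenius eigenvalues generate a torsion-free group of that rank. These are theorems of Serre, see \cite[Section~3]{Pin98}.
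\item The Hodge--Tate cocharacters take values in $M_\ell$, by Sen's theorem \cite{Ser79}. By (1), as $\qbar\hookrightarrow\C_\ell$ varies, their $G$-conjugacy classes run through all Galois conjugates of the class of the Hodge cocharacter. These conjugates generate $G$. In particular $\fm$ surjects onto $\fg^{\mathrm{ab}}$.
\item For large $p$, the closure $\mathcal M_p$ of $M_p$ in $\mathrm{GL}(T_pA)$ is reductive over $\Z_p$ \cite{Win02}.
\end{enumerate}
A Shimura variety is finite over its adjoint Shimura variety. So a complex abelian variety whose adjoint Mumford--Tate datum is a factor of that of $A$ is defined over $\qbar$.

\paragraph
Over an algebraically closed field, and in any realization, $\fg$ is the sum of its center and of simple ideals $\fg_i$. These are defined over totally real fields \cite[2.3.4]{Del79}.

A \textit{constituent} is the image $W$ in homology of a primitive idempotent of $\End(A)\otimes\qbar$. It is irreducible under $\fg$ and under $\fm$. We write $W=\bigotimes W_i$ with $W_i$ a nontrivial irreducible $\fg_i$-module, and say that $W$ \textit{involves} these $i$. A tensor product of two nontrivial representations of a simple Lie algebra is reducible. Hence each simple ideal of $\fm$ acts on at most one $W_i$.

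In the de Rham realization, call $i$ \textit{active} when a cocharacter of $G_\dR$ splitting $\Fil$ has a nonzero component in $\fg_i$. A constituent involves at most one active index. Each $\Q$-simple factor of $\fg$ has at least one.

\paragraph\label{Par:Generic}
Call $v\mid p$ \textit{generic} when $p$ is odd, $K_v=\Q_p$, the reduction $A_v$ is good, and $v$ is as in (3). Such places have density one. The Frobenius endomorphism $\pi$ of $A_v$ then generates a maximal torus of $M_\ell$ for each $\ell\ne p$.

Let $M_v\subseteq G_{\dR,K_v}$ be the crystalline realization of $M_p$, with Lie algebra $\fm_v$. The operator $\varphi_v$ generates a maximal torus of $M_v$, with Lie algebra $\ft_v$. The Tannakian group of the filtered $\varphi$-module $V_\dR\otimes K_v$ lies in $M_v$. It contains $\varphi_v$ and a cocharacter $\mu_v$ splitting $\Fil$.

\begin{lemma}[Bost]\label{Lem:Bost}
A $K$-subspace $U\subseteq V_\dR$ that is stable under almost all $\varphi_v$ is the homology of an abelian subvariety.
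\end{lemma}

\begin{proof}
Identify $V_\dR$ with the Lie algebra of the universal vector extension $A^\natural$. The $p$-th power map modulo $v$ is induced by Frobenius. By \cite[Theorem~2.3]{Bos01}, $U$ is therefore the Lie algebra of a connected subgroup of $A^\natural$. If $B\subseteq A$ is its image, the universal property gives $U\supseteq\Lie B^\natural$.

Passing to $A/B$, we may assume $U\subseteq\Fil$. Then $U^\perp$ surjects onto $\Lie A^\vee$. The same argument shows that $U^\perp$ is everything, so $U=0$.
\end{proof}

\section{Interlude: two lemmas on forms}\label{Sec:Interlude}

\paragraph
Let $E/\Q_p$ be finite with uniformizer $\varpi$. Let $\mathcal X\subseteq\PP^n_{\cO_E}$ be smooth and locally closed, and let $S$ be locally closed in its special fiber. Tubes \cite{LS07} are taken in the closure of $\mathcal X$. Write $[S]$ for the set of $\cO_{\C_p}$-points of $\mathcal X$ whose reduction modulo $\varpi$ factors through $S$.

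\begin{lemma}\label{Lem:Count}
Let $\mathcal W$ be a closed analytic subset of dimension at most $w$ in a strict neighborhood of $]S[$ in $]\bar S[$. Let $\cO$ be $\cO_E$ or $\cO_{\breve E}$. For $1\le D\le T$, the forms $f$ of degree $D$ over $\cO$ with $\|f\|\le|p|^T$ on $\mathcal W\cap[S]$ make up a submodule of colength at most $CT^{w+1}$.
\end{lemma}

\begin{proof}
Using a finite cover, we may assume $S=\bar S\cap\{g\ne0\}$, where $g$ is a form divisible by a coordinate $X_0$ and vanishing on the boundary of $\mathcal X$. Let $\xi_j$ be the monomials of degree $\deg g$ divided by $g$. Let $\eta_i$ be lifts of homogeneous equations of $\bar S$, divided by powers of $g$. Fix $\beta\in p^\Q$ with $|\varpi|<\beta<1$. For $\alpha\in p^\Q$ slightly larger than $1$, the affinoid
\[
\mathcal U=\{|\xi_j|\le\alpha,\ |\eta_i|\le\beta\}
\]
lies in the strict neighborhood. On $[S]$ we have $|\xi_j|\le1$ and $|\eta_i|\le|\varpi|$.

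Over a finite extension $\cO'$ of $\cO$ with uniformizer $\varpi'$, rescale the $\xi_j$ and $\eta_i$. This embeds $\mathcal W\cap\mathcal U$ in a unit polydisc, with coordinates $z$ satisfying $|z|\le|\varpi'|$ on $[S]$. Let $\mathcal R$ be the image of $\cO'\langle z\rangle$ in the functions on $\mathcal W\cap\mathcal U$, and put $I=(\varpi',z)$. Since $\dim\mathcal R\le w+1$, the length of $\mathcal R/I^k$ is $O(k^{w+1})$.

For a fixed $c$ we have $p^{cD}f/X_0^D\in\mathcal R$. The required bound on $f$ holds as soon as this element lies in $I^{CT}$.
\end{proof}

\paragraph\label{Par:Product}
We use this with the pigeonhole principle: a subgroup of $\Z^J$ of index at most $e^X$ contains a nonzero vector with entries at most $e^{X/J}$ in absolute value. We also use the product formula. A nonzero vector $\xi$ in the fiber of $\cO(D)$ at $y\in\PP^n(\qbar)$ satisfies
\[
\sum_wn_w\log\|\xi\|_w=-Dh(y),
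\]
where the $n_w$ are the normalized local degrees.

\begin{lemma}\label{Lem:Interpolation}
Let $\mathcal L_1,\dots,\mathcal L_s$ be smooth formal subschemes of $\PP^n_{\qbar}$ at distinct points. Assume that none contains a formal branch of an algebraic subvariety of positive dimension. Then for each $\epsilon>0$ there are arbitrarily large $T$, and $D\le\epsilon T$, such that the forms of degree $D$ surject onto the jets of order less than $T$ along the $\mathcal L_i$.
\end{lemma}

\begin{proof}
Let $I_k$ be the ideal sheaf of the finite scheme of jets of order less than $k$. For an integral curve $Y$, let $e_k(Y)$ be the degree of the divisor cut out by $I_k$ on its normalization. Each branch contributes the minimum of $k$ times its multiplicity and its order of contact with $\mathcal L_i$. So $e_k(Y)/k$ is non-increasing in $k$.

We claim that for some $k$, all curves satisfy $e_k(Y)\le\frac\epsilon2k\deg Y$. If not, choose a violating curve $Y_k$ for each $k$. Let $Z$ be a minimal closed set containing $Y_k$ for infinitely many $k$. It is irreducible. By hypothesis $I_k\cO_Z$ has colength $O(k^{\dim Z-1})$. So for large $k$ it contains a form of degree at most $\frac\epsilon2k$ that is nonzero on $Z$. By B\'ezout's theorem this form vanishes on every $Y_{k'}\subseteq Z$ with $k'\ge k$, contradicting minimality.

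The claim says that the $s$-invariant of $I_k$ is at most $\frac\epsilon2k$. By \cite[Theorem~5.4.22]{Laz04} this invariant is $\lim_j\operatorname{reg}(I_k^j)/j$. Thus $H^1(I_k^j(D))=0$ for $j$ large and $D=\lfloor\epsilon kj\rfloor$. As $I_k^j\subseteq I_{kj}$, we can take $T=kj$.
\end{proof}

\section{Orbits of self-isogenies}\label{Sec:Orbits}

\paragraph\label{Par:OrbitSetup}
Let $B/K$ be principally polarized, with good reduction at an absolutely unramified place $v\mid p$, and let $\ell\ne p$. A self-dual lattice $L\subset V_\ell B$ defines a principally polarized $B_L$ with an $\ell$-power quasi-isogeny $B\to B_L$. Suppose given a free group $\Gamma$ of rank two, consisting of elements $t\in\End(B_v)[1/\ell]$ with $tt^\dagger=1$, and an element $u\in\End(B_v)$. Assume that
\begin{equation}\label{Eq:Star}
u\text{ preserves }\sigma tT_\ell B\text{ for all }\sigma\in\Gal(\qbar/K)\text{ and }t\in\Gamma.\tag{$\ast$}
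\end{equation}

Fix $m\ge3$ prime to $p\ell$ with $m^2>4\tr(uu^\dagger)$. Let $\mathcal P\subseteq\PP^n$ be the smooth quasi-projective $\Z[1/m]$-scheme classifying principally polarized abelian schemes with a level $m$ structure and a basis of de Rham homology. After an extension of $K$ unramified at $v$, choose such structures on $B$, integral at $v$. Transporting them to $B_L$ gives points $y_L\in\mathcal P(\qbar)\cap\mathcal P(\zpbr)$ with $\sigma y_L=y_{\sigma L}$. We write $y_t$ when $L=tT_\ell B$.

\paragraph
We may shrink $\Gamma$, so assume that $t\equiv1$ modulo $mp$ for all $t\in\Gamma$. Let $R$ be the completed local ring of $\mathcal P_{\zpbr}$ at the reduction of $y_1$.

The group $\Gamma$ acts on $\Spec R$ from the right. Given a deformation $\mathcal B$ of $B_v$, form $\mathcal B_{tT_\ell B}$ with its transported structures, and use $t$ to identify its special fiber with $B_v$. Then $y_t=y_1t$.

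Among the non-cyclic subgroups of $\Gamma$, choose one for which the Zariski closure $\mathfrak Z\subseteq\Spec R[1/p]$ of the orbit of $y_1$ is minimal. Replace $\Gamma$ by a rank two subgroup of it. Now every non-cyclic subgroup of $\Gamma$ has dense orbit in $\mathfrak Z$. Applying this to the stabilizer of a component through $y_1$, we see that $\mathfrak Z$ is irreducible. So the Zariski closure $Z\subseteq\mathcal P_{\qbar}$ of $\{y_t\}$ is irreducible. Write $|t|$ for word length in free generators of $\Gamma$.

\begin{lemma}\label{Lem:Height}
We have $h(y_t)\le C(1+|t|)^2$.
\end{lemma}

\begin{proof}
Write $t=t_1\cdots t_r$ as a reduced word and put $L_i=t_1\cdots t_iT_\ell B$. The Faltings height of $B_{L_i}$ is $O(1+i)$. Hence so is the Weil height of its point on the Siegel variety \cite{Fal83}.

Cover the Siegel variety by finitely many open sets on which de Rham homology is trivialized. The quasi-isogenies $B_{L_i}\to B_{L_{i+1}}$ are points of one fixed finite cover. Their matrices in these trivializations are regular functions of the point, so they have height $O(1+i)$. The basis at $y_t$ is given by the product of these $r$ matrices.
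\end{proof}

\begin{lemma}\label{Lem:Zero}
There is a constant $C$ such that a form $f$ of degree $D\ge2$ over $\Z$ that vanishes at $y_t$ for all $|t|\le C\log D$ vanishes on $Z$.
\end{lemma}

\begin{proof}
Let $\fY\subseteq\Spec R[1/p]$ be closed and irreducible, and let $Y$ be the closure of its image in the generic fiber of $\mathcal P_{\zpbr}$. Call $\fY$ a \textit{branch} when it has the same codimension as $Y$. By flatness this means that it is a component of the preimage of $Y$. Its degree is that of $Y$. We need three facts.
\begin{enumerate}
\item A variety of degree $\delta$ has at most $\delta$ branches. Indeed, its closure in $\PP^n_{\zpbr}$ has a finite linear projection of generic degree $\delta$ onto a projective space. Its completed local ring is then a direct factor of a torsion-free module of rank $\delta$ over a regular local ring.
\item If $f$ does not vanish on a branch $\fY$ of degree $\delta$, the components of $\fY\cap\{f=0\}$ are branches of components of $Y\cap\{f=0\}$. There are at most $D\delta$ of them, each of degree at most $D\delta$.
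\item If $\fY$ is a branch of degree $\delta$, then $\fY t$ is a branch of degree at most $C^{|t|}\delta$. Indeed, the generators act through a fixed finite \'etale correspondence on $\mathcal P$, to which B\'ezout's theorem applies.
\end{enumerate}

Let $\fY_r$ be the locus of $y$ with $f(yt)=0$ for all $|t|\le r$. Its components are obtained from $\Spec R[1/p]$ by at most $\dim\mathcal P$ successive cuts with these equations. So there are at most $(De^r)^C$ of them.

Put $r_0=0$ and $r_{j+1}=r_j+s_j$, where $s_j=O(r_j+\log D)$ is chosen with
\[
3^{s_j}>(4s_j+1)(De^{r_j})^C.
\]
For $j\le\dim\mathcal P+1$ we have $r_j=O(\log D)$, so we may assume $y_1\in\fY_{r_j}$. Let $d_j$ be the largest dimension of a component of $\fY_{r_j}$ that meets $y_1\Gamma$. Then $d_j=d_{j+1}$ for some $j$. Choose a component $\fY$ of $\fY_{r_{j+1}}$ of this dimension meeting $y_1\Gamma$.

For $|t|\le s_j$, the translate $\fY t$ lies in $\fY_{r_j}$ and meets $y_1\Gamma$. It is therefore a component of $\fY_{r_j}$. By pigeonhole, the stabilizer of $\fY$ has more than $4s_j+1$ elements of length at most $2s_j$. A cyclic subgroup of a free group cannot have that many. Hence $\fY\supseteq\mathfrak Z$, and $f$ vanishes at every $y_t$.
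\end{proof}

\begin{proposition}\label{Prop:Horizontal}
Regard the crystalline realization of $u$ as a constant matrix $u_{\mathrm{cris}}$ in the tautological basis on $\mathcal P$. It is horizontal for the Gauss--Manin connection on the smooth locus of $Z_{\C_p}$.
\end{proposition}

\begin{proof}
Over the special fiber of $\mathcal P$, consider the scheme of endomorphisms $a$ that agree with $u$ on the level structure and satisfy $\tr(aa^\dagger)=\tr(uu^\dagger)$. It is finite and unramified. By the choice of $m$ it has at most one point in each geometric fiber, so it is a closed subscheme. By \eqref{Eq:Star} it contains the reductions of all $\sigma y_t$. Stratify it into smooth locally closed subschemes $S$.

The Gauss--Manin connection is the realization of an overconvergent $F$-isocrystal \cite[Th\'eor\`eme~5]{Ber86}, \cite{Tsu03}. On $S$, the endomorphism $a$ acts on the underlying convergent $F$-isocrystal. Restriction from overconvergent to convergent $F$-isocrystals on a smooth variety is fully faithful \cite[Theorem~1.1]{Ked04}. So $a$ defines a horizontal matrix $a_S$ on a strict neighborhood of $]S[$. If $\sigma y_t$ reduces into $S$, then $a_S(\sigma y_t)=u_{\mathrm{cris}}$, since the basis there was transported by an isogeny.

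Let $\mathcal W_S$ be the locus in $Z^{\mathrm{an}}$ where $a_S=u_{\mathrm{cris}}$, and put $k=\dim Z$. If some $\mathcal W_S$ has dimension $k$, then $\nabla u_{\mathrm{cris}}$ vanishes on a nonempty analytic open subset of the smooth locus of $Z$. It then vanishes on all of it.

Suppose instead that all $\mathcal W_S$ have dimension less than $k$. Choose $k+1$ coordinates that are algebraically independent on the cone over $Z$, and put $T=\lfloor D^{1+1/k}\rfloor$. By Lemma~\ref{Lem:Count} and pigeonhole, there is a nonzero form $f$ of degree $D$ in these coordinates, with integer coefficients at most $e^{CD}$, such that $\|f\|\le|p|^T$ on every $\mathcal W_S\cap[S]$.

Let $K'\supseteq K$ be a number field over which $Z$ is defined. The bound applies to all conjugates of $y_t$ over $K'$. So if $f(y_t)\ne0$, the product formula gives
\[
T\log p\le[K':\Q]\,(Dh(y_t)+CD).
\]
By Lemma~\ref{Lem:Height}, this fails for $|t|\le C\log D$ once $D$ is large. Thus $f$ vanishes on $Z$ by Lemma~\ref{Lem:Zero}, a contradiction.
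\end{proof}

\section{Simple factors of the $\ell$-adic monodromy}\label{Sec:Monodromy}

Fix $\ell$. In this section $\fm_i$ is the image of $\fm$ in $\fg_i$ over $\qbar_\ell$. We may assume that $A$ is principally polarized.

\begin{theorem}\label{Thm:Simple}
Each $\fm_i$ is simple.
\end{theorem}

\begin{proof}
By Schur's lemma $\fm_i$ is semisimple and nonzero. Suppose that $\fm_1$ is not simple. Choose a constituent $W$ involving $1$, and let $\varepsilon\in\End(A)\otimes\qbar$ be the corresponding central idempotent. Write $W=\bigotimes_jU_j$ according to the simple ideals of $\fm$. At least two of the $U_j$ are tensor factors of $W_1$.

\smallskip
\textit{Step 1: two idempotents.}
Choose a generic place $v\nmid\ell$, and an isomorphism $\C_p\cong\C$ over $\qbar$. The algebra $\mathcal E$ generated by $\pi$ and the center of $\End^0(A)$ is a product of fields on which $\dagger$ is complex conjugation. Let $F$ be a CM field that splits $\mathcal E$ and over which $\fg_1$ is defined. Let $\lambda$ be the place of $F$ given by $\qbar\subset\qbar_\ell$. Extend $\dagger$ by complex conjugation on $F$. Then every idempotent of $\mathcal E\otimes F$ is self-adjoint.

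Let $\mathcal D\subseteq\End(V)\otimes F$ be the $F$-algebra generated by $\varepsilon\fg_1$. It is a form of $\End(W_1)$ with unit $\varepsilon$, and it is stable under $\dagger$ and $G$.

Since $\pi$ generates a maximal torus of $M_\ell$, there is an idempotent $e_j\in\varepsilon(\mathcal E\otimes F)$ that acts $\lambda$-adically as the projector onto the highest weight line of $U_j$. The product of the $e_j$ has rank one on $W$. The rank is the same in the crystalline realization. So for some $j'$, the crystalline realization of $e'=e_{j'}$ does not commute with $\mathcal D$. Choose $j\ne j'$ with $U_j$ a factor of $W_1$, and put $e=e_j$. In $\End(V_\ell)\otimes_{\Q_\ell}F_\lambda$ we have
\begin{equation}\label{Eq:Commute}
e\in\mathcal D\otimes_FF_\lambda,\qquad[\sigma e\sigma^{-1},e']=0\quad\text{for }\sigma\in\Gal(\qbar/K).
\end{equation}
Taking adjoints gives the same at $\bar\lambda$.

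\smallskip
\textit{Step 2: the group $\Gamma$.}
By the four squares theorem, $F^3$ with the form $\tr_{F/\Q}\sum x_i\bar y_i$ embeds isometrically in some $\Q^n$. Put $B=A^n$. The algebra $\mathrm M_3(\End^0(A_v)\otimes F)$ embeds in $\End^0(B_v)$, compatibly with $\dagger$, acting by zero on the orthogonal complement.

The group $\mathrm{SU}_3$ is isotropic at the place below $\lambda$. So its elements that are integral outside $\lambda$ and $\bar\lambda$ form a lattice in a non-compact simple $\ell$-adic group. By the Tits alternative every finite index subgroup contains a free group of rank two. On a congruence subgroup, $\gamma\mapsto1+e(\gamma-1)$ is an injective homomorphism into the unitary group of $\End(B_v)[1/\ell]$. Let $\Gamma$ be a rank two free subgroup of the image.

For $t\in\Gamma$, the components of $t^{\pm1}$ at the places above $\ell$ other than $\lambda,\bar\lambda$ are bounded. By \eqref{Eq:Commute}, the elements $(\sigma t)^{-1}e'(\sigma t)$ are therefore bounded in $\End(V_\ell B)$. So a nonzero integer multiple $u$ of $e'$ satisfies \eqref{Eq:Star}. We obtain an irreducible variety $Z$ on which $u_{\mathrm{cris}}$ is horizontal.

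\smallskip
\textit{Step 3: the monodromy on $Z$ is finite.}
Let $\mathcal C\subseteq\End(V^n)$ be the commutant of $\mathrm M_3(\mathcal D)$. It is a sub-Hodge structure, and its own commutant is $\mathrm M_3(\mathcal D)+\Q$. At each $y_t$ the inclusion
\[
\mathcal C\hookrightarrow\End(V^n)=\End H_1(B_{tT_\ell B},\Q)
\]
is a Hodge class. Its norm does not depend on $t$, and its denominator is bounded by \eqref{Eq:Commute}.

The locus of integral Hodge classes of bounded norm is algebraic and finite over the base \cite[Theorem~1.1]{CDK95}. So, off a proper closed subset of $Z$, every such class has a finite monodromy orbit. Choose a smooth point $y_t$ off that subset. Let $N$ be the connected algebraic monodromy group at $y_t$, and $\mathcal N\subseteq\End(V^n)$ its double commutant. By the theorem of the fixed part, $\mathcal N$ is stable under $G$. It commutes with $\mathcal C$ and with $u_{\mathrm{cris}}$.

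Thus $\mathcal N\subseteq\mathrm M_3(\mathcal D)+\Q$. The matrix entries of its elements, together with $\varepsilon$, generate a $G$-stable $F$-subalgebra $\mathcal D'\subseteq\mathcal D$. It commutes with the crystalline realization of $e'$, so $\mathcal D'\ne\mathcal D$.

A $\fg_1$-stable unital subalgebra of $\End(W_1)$ is simple, since $W_1$ is irreducible. It therefore splits $W_1$ as a tensor product of two $\fg_1$-modules, one of which must be trivial. Hence $\mathcal D'=F\varepsilon$ and $\mathcal N\subseteq\End^0(B)$. The group $N(\mathbb R)$ then preserves the Hodge metric, and the monodromy is finite.

\smallskip
\textit{Step 4: conclusion.}
It follows that $Z$ maps to a point of the Siegel variety. So for $t\in\Gamma$ there is a unitary $a\in\End(B)[1/\ell]$, congruent to $1$ modulo $m$, with $aT_\ell B=tT_\ell B$. Then $t^{-1}a$ is an automorphism of the polarized variety $B_v$ that is trivial modulo $m$, so $t=a$. Taking $t\ne1$, we find that $e$ commutes with the Galois action. This is absurd, since $e$ is a projector of rank one on $U_j$.
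\end{proof}

\begin{lemma}\label{Lem:Twist}
Let $\psi$ be an automorphism of $\fg_{\qbar_\ell}$ fixing $\fm$ and the center pointwise. Then $W\circ\psi\cong W$ for every constituent $W$.
\end{lemma}

\begin{proof}
The representation $W'=W\circ\psi$ is defined over $\qbar$. Let $V'$ be the irreducible rational representation of $\fg$ containing it. It integrates to a finite cover of $G$.

By \ref{Par:Facts}(4), all Galois conjugates of the Hodge cocharacter have the same weights on $W'$ as on $W$. So $V'$ is a Hodge structure of type $\{(-1,0),(0,-1)\}$. It is polarizable, because the Weil operator of $V$ induces a Cartan involution. It comes from an abelian variety $A'$, which is defined over $\qbar$ by \ref{Par:Facts}. Now $W$ and $W'$ are isomorphic under $\fm$. Faltings's theorem for $A\times A'$ shows that they are isomorphic under $\fg$.
\end{proof}

\begin{proposition}\label{Prop:Types}
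Let $W$ be a constituent involving $i$. Then $W_i$ is a minuscule $\fm_i$-module, and one of the following holds.
\begin{enumerate}
\item $\fm_i=\fg_i$.
\item \textup{(Exterior type.)} $\fm_i=\fsl_n$ and $W_i=\bigwedge^j$, with $n\ge5$ and $2\le j\le n-2$. Moreover $\fm_i$ is a maximal proper subalgebra of $\fg_i$.
\item \textup{(Spin type.)} $\fm_i=\fso_n\ne\fg_i$ with $n\ge9$. Moreover a simple factor of $A$ has dimension divisible by $16$.
\end{enumerate}
If $i\ne i'$ are not of spin type and $\fg_i\cong\fg_{i'}$, then $\fm$ surjects onto $\fm_i\oplus\fm_{i'}$.
\end{proposition}

\begin{proof}
The simple algebra $\fm_i$ is irreducible on $W_i$. By \ref{Par:Facts}(4) it contains a semisimple element with exactly two eigenvalues. So it is classical, and $W_i$ is a standard representation, an exterior power, or a spin or half-spin representation \cite{Ser79}.

If $\dim W_i\ge3$ and $\fm_i$ preserves a nondegenerate bilinear form, then $\fg_i\ne\fsl(W_i)$. This is Lemma~\ref{Lem:Twist} for the negative transpose. It gives (1) for standard representations. An exterior power is maximal in the smallest of $\fsl(W_i)$, $\fso(W_i)$, $\mathfrak{sp}(W_i)$ containing it \cite[Theorem~1.5]{Dyn52}, and $\fg_i$ is either $\fm_i$ or this classical algebra. So we have (1) or (2).

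Among the spin representations with $n\le8$, only that of $\fso_7$ is not standard. There $\fg_i\ne\fso_8$, by Lemma~\ref{Lem:Twist} for the outer automorphism fixing $\fm_i$.

For $n\ge9$, the dimension of $W_i$ is $2^k$ with $k\ge4$. Let $A_0$ be the simple factor to which $W$ belongs. Its homology is a sum of $N$ Galois conjugates of $W$. If $32\nmid2\dim A_0$, then $k=4$, and both $N$ and $\dim W/\dim W_i$ are odd. The polarization then forces $W$, and hence $W_i$, to be symplectic. But the $16$-dimensional spin representations of $\fso_9$ and $\fso_{10}$ are not.

For the last claim, suppose that one simple ideal of $\fm$ maps onto both $\fm_i$ and $\fm_{i'}$. The resulting isomorphism extends to $\fg_i\cong\fg_{i'}$. This is clear in case (1). In case (2) the two exterior powers have the same dimension, so they are isomorphic or dual. Apply Lemma~\ref{Lem:Twist} to the automorphism exchanging $\fg_i$ and $\fg_{i'}$. It shows that $W$ involves $i'$ as well, so $W$ is reducible under $\fm$, a contradiction.
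\end{proof}

\section{Frobenius eigenspaces and the Hodge filtration}\label{Sec:Slope}

For a subspace $U\subseteq V_\dR\otimes\C_p$, write $\bar U$ for its image in $\Lie A\otimes\C_p$.

\begin{proposition}\label{Prop:Slope}
Let $v$ be generic and let $W\subseteq V_\dR\otimes\C_p$ be a constituent. Let $U\ne0$ be a sum of eigenspaces of $\varphi_v$ on $W$. For every subspace $\bar U_0\subseteq\bar U$ defined over $\qbar$,
\[
\dim(\bar W/\bar U)\le\Bigl(1-\frac{\dim U}{\dim W}\Bigr)\dim(\bar W/\bar U_0).
\]
\end{proposition}

\begin{proof}
Put $b=\dim\bar W/\bar U$, $c=\dim\bar W/\bar U_0$ and $\rho=\dim U/\dim W$. Suppose that $b>(1-\rho)c$.

Choose a number field $F$ and idempotents $\varepsilon\in\End(A)\otimes F$ and $e\in\Q[\pi]\otimes F$ cutting out $W$ and $U$. Let $B=\varepsilon(A\otimes\cO_F)$, of dimension $g$. Since $\varepsilon$ is primitive, the only $F$-stable abelian subvarieties of $B$ are $0$ and $B$. The subvariety $B'=eB_v$ of the reduction has dimension $\rho g$.

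The space $\Lie B\otimes\C_p$ decomposes according to the embeddings of $F$, and the summand for the given embedding is $\bar W$. Let $\fw\subseteq\fu$ be obtained by adding all the other summands to $\bar U_0\subseteq\bar U$. They have codimensions $c$ and $b$. After enlarging $K$, the space $\fw$ is defined over $K$, and $\fu$ over $E=K_v$. Fix a projective embedding of $B$ extending to its model at $v$.

\smallskip
\textit{Step 1: an analytic subgroup.}
An invariant differential that vanishes on $\fu$ has class zero in $H^1_{\mathrm{rig}}(B')=H^1_\dR(\,]B'[\,)$. So it has an analytic primitive on the tube $]B'[$, which we normalize to vanish at $0$. The tube is a connected group, so the primitive is a homomorphism.

The common kernel $\mathcal W$ of these primitives has dimension $g-b$. It contains the torsion points of the tube and the exponential of a small polydisc in $\fw$.

\smallskip
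\textit{Step 2: an auxiliary form.}
Fix $\eta>0$ with $(1-\rho)(c+\eta)<b$. Let $D$ be large, let $T=\lfloor D(\log D)^2\rfloor$, and take $N$ prime to $p$ with $N^{2g}\asymp D^{c+\eta}$. The group
\[
\Omega=B[N]+(\mathcal W\cap[B'])
\]
is a union of $N^{2g(1-\rho)}$ translates of $\mathcal W\cap[B']$ by points over $\breve E$. Fix a complete system of addition laws over $\cO_E$. A translate of a form of degree $D$ is then given by boundedly many forms of degree at most $CD$ over $\cO_{\breve E}$.

By Lemma~\ref{Lem:Count}, the forms over $\cO_{\breve E}$ with $\|f\|\le|p|^T$ on $\Omega$ have colength at most $CN^{2g(1-\rho)}T^{g-b+1}$. This module is stable under Frobenius, so it descends to $\cO_E$ with the same colength. The bound is $o(D^{g+1})$. Use $g+1$ coordinates that are algebraically independent on the cone over $B$. By pigeonhole we get a form $f$ of degree $D$, nonzero on $B$, with integer coefficients at most $e^D$ and with $\|f\|\le|p|^T$ on $\Omega$.

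\smallskip
\textit{Step 3: vanishing.}
We claim that $f$ vanishes to order more than $gD$ along $\fw$ at each $P\in B[N]$. If not, let $\xi$ be a nonzero derivative of lowest order, with respect to a $K$-basis of $\fw$. It is a well-defined vector in the fiber of $\cO(D)$ at $P$.

At the places above $v$, Cauchy's inequality gives $\|\xi\|\le|p|^{T-CD}$. At any other place, compute $\xi$ in an affine chart on which the coordinates of $P$ have absolute value at most $1$. The invariant vector fields are polynomial derivations there, so these places contribute at most $CD\log D$ in total. Torsion points have bounded height. This contradicts the product formula for large $D$.

\smallskip
\textit{Step 4: the zero estimate.}
By Philippon's theorem \cite[Th\'eor\`eme~2.1]{Phi86}, there is an abelian subvariety $B''\ne B$ with
\[
D^{\dim(\fw+\Lie B'')/\Lie B''}\,N^{2\dim B/B''}\le CD^{\dim B/B''}.
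\]
Let $\delta(B'')$ be the dimension of the image of $\Lie B''$ in $\Lie B/\fw$. The inequality reads $N^{2\dim B/B''}\le CD^{c-\delta(B'')}$.

The function $\delta$ is submodular, so there is a unique largest nonzero abelian subvariety minimizing $\delta/\dim$. It is $F$-stable because $\fw$ is, so it equals $B$. Hence $c-\delta(B'')\le(c/g)\dim B/B''$. This gives $N^{2g}\le CD^c$, contrary to the choice of $N$.
\end{proof}

\section{Hecke translates of a formal leaf}\label{Sec:Leaf}

In this section $A$ is principally polarized and has no index of spin type. We also assume that $G^{\mathrm{ad}}$ is $\Q$-simple and that each constituent involves at most one index. By Proposition~\ref{Prop:Types}, the derived algebra of $\fm_v$ is then the sum of its projections $\fm_{v,i}$.

\begin{proposition}\label{Prop:Leaf}
There is no subalgebra $\fk=\bigoplus\fk_i$ of $\fg_\dR$, with $\fk_i\subseteq\fg_i$ defined over $K$, such that
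\begin{enumerate}
\item $\fk$ is stable under almost all $\varphi_v$,
\item for a density one set of generic $v\mid p$, each active $i$ is of exterior type at $p$ and $\fk_i\otimes K_v=\fm_{v,i}$.
\end{enumerate}
\end{proposition}

We assume that $\fk$ exists, and derive a contradiction in the rest of the section.

\paragraph
After enlarging $K$, there is a cocharacter $\mu$ of $G_\dR$ that splits $\Fil$ and normalizes $\fk$, since $\mu_v$ is one over $K_v$. Write $V_\dR=\Fil\oplus V'$ for the splitting. Put $\fu=\fk\cap\Hom(\Fil,V')$ and $d=\dim\fu$.

Let $2\le j\le n-2$. A semisimple element of $\fsl_n$ with exactly two eigenvalues on $\bigwedge^j$ has eigenspaces of dimensions $1$ and $n-1$ on the standard representation. So an active factor $\fsl_n$ contributes $n-1$ to $d$.

Let $\mathcal X$ be the Siegel variety of level $12$, and $x\in\mathcal X(K)$ a point given by $A$. The period map of the Gauss--Manin connection identifies the completion of $\mathcal X_K$ at $x$ with that of the Lagrangian Grassmannian at $\Fil$. Let $\mathcal L$ be the formal subscheme corresponding to $(1+\fu)\Fil$. It is smooth of dimension $d$, and it converges at every place of $K$. Choose algebraic functions $z=(z_1,\dots,z_d)$ near $x$ that restrict to coordinates on $\mathcal L$.

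\begin{lemma}\label{Lem:Transcendental}
$\mathcal L$ contains no formal branch of an algebraic subvariety of positive dimension.
\end{lemma}

\begin{proof}
Suppose it does, and pull the variation of Hodge structure back to a resolution of that subvariety. By analytic continuation, its period map lands in the orbit of $\Fil$ under the group with Lie algebra $\fk_\C$. This orbit is closed. In particular the Hodge tensors of $A$ remain Hodge, and the generic Mumford--Tate group is $G$.

The connected monodromy group is nontrivial and normal in $G^{\mathrm{der}}$ \cite[Theorem~1]{And92}, so it is $G^{\mathrm{der}}$. Hence the orbits of $\Fil$ under $\fk$ and $\fg$ agree. For active $i$, the algebra $\fk_i$ then contains one nonzero weight space of $\mu$ on $\fg_i$, and by duality it contains the other. These generate $\fg_i$, whereas $\fk_i\ne\fg_i$.
\end{proof}

\begin{lemma}\label{Lem:Integral}
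For almost all $v$, the leaf $\mathcal L$ comes from a closed formal subscheme $\Spf\cO_v[[z]]$ of the deformation space of $A_v$. If $v$ is moreover as in \ref{Prop:Leaf}\textup{(2)}, and $R=\zpbr[[z]]$, then
\begin{enumerate}
\item $\pi_1(\Spec R[1/p])$ acts on $V_p$ through $M_p$,
\item the abelian scheme over $R/p$ is generically ordinary.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Faltings's description of deformation spaces \cite[Section~7]{Fal99}, \cite[Section~4]{Moo98}. Let $\Spf\cO_v[[t]]$ be the completion of $1+\fu$, with tautological element $u$ and Frobenius lift $\sigma(t)=t^p$. It is a closed formal subscheme of the deformation space of the polarized variety $A_v$, with $A$ at $t=0$. Its Dieudonn\'e module and Hodge filtration are constant, and its Frobenius is $u\cdot(\varphi_v\otimes\sigma)$.

Horizontality of Frobenius says that the connection form $\theta$ satisfies
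\[
\theta=-du\,u^{-1}+\operatorname{Ad}(u)(\varphi_v\otimes\sigma^\ast)\theta.
\]
Iterating this identity converges $t$-adically, so $\theta$ takes values in $\fk$. The period map therefore lands in the $\fk$-orbit of $\Fil$. By dimension, this subscheme gives $\mathcal L$. For almost all $v$ the $z_i$ are integral coordinates on it.

In the situation of (1), the element $u$ lies in $M_v$ and $\theta$ takes values in $\fm_v$. So the tensors defining $M_v$ extend over $R$ to horizontal Frobenius-invariant tensors in $\Fil^0$. Such tensors have \'etale realizations on the rigid generic fiber, compatible with the comparison isomorphism at $t=0$ \cite[Section~7.1]{Kim18}. Finite \'etale covers of $\Spec R[1/p]$ have the same connected components as their analytifications \cite[Section~7]{dJ95}. This proves (1).

For (2), we may argue on each constituent $W$. If $W$ involves no active index, its $p$-divisible group is \'etale or multiplicative. Otherwise, write $\varphi_v$ as the product of an integral automorphism $w$ and the value of $\mu$ at $p^{\pm1}$. Both $\varphi_v$ and $\mu$ act on the active $\fk_i$ by inner automorphisms, so $w$ does too. Modulo $p$, the conjugate filtration is $uwV'$, and $wV'$ is an $\mathrm{SL}_n$-translate of $V'$ on $W$. So a general $\mathrm{SL}_n$-translate of $\Fil$ is transverse to $wV'$. The translates $u^{-1}\Fil$ are dense among all translates, which proves (2).
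\end{proof}

\paragraph\label{Par:Gauss}
Enlarge $K$ so that it splits the center of $\End^0(A)$ and the Frobenius torus at one generic place. Call a prime $p$ \textit{good} when it is large, it splits completely in $K$, and all $v\mid p$ are as in \ref{Prop:Leaf}(2). Good primes have positive density. For them $\mathcal M_p$ is split, and $\End(A)\otimes\Z_p$ is a product of matrix algebras.

Let $v$ divide a good prime. Let $\kappa$ be an algebraic closure of the fraction field of $R/p$. Expansion at the Gauss point is the homomorphism
\[
R\to W(\kappa)[[\tau]],\qquad z_i\mapsto[z_i]+\tau_i.
\]
The pulled back abelian scheme is ordinary. After choosing a path, its Tate module is $T_pA$, with a connected part $V^0\subseteq V_p$. Put
\[
\fn_\Q=\fm\cap\Hom(V_p/V^0,V^0),\qquad\fn_L=\{X\in\fn_\Q:XL\subseteq L\}
\]
for a lattice $L\subset V_p$, and let $\fn=\fn_{T_pA}$. Write $\hat T(\Lambda)$ for the formal torus with cocharacter lattice $\Lambda$.

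Inertia at $\tau=0$ acts on $V^0$ by the cyclotomic character, and trivially on the quotient. By Lemma~\ref{Lem:Integral}(1), the filtration is therefore split by a cocharacter of $M_p$. On each constituent its weights have the multiplicities of the Hodge filtration. So $\fn_\Q$ is the sum, over the active factors $\fsl_n$, of the nilradical of the stabilizer of a line or hyperplane. In particular $\fn$ has rank $d$.

Let $q(\tau)$ be the Serre--Tate parameter. The geometric monodromy of the $\tau$-polydisc is given by the Kummer classes of $q(\tau)$, and it lies in $1+\fn$. If a character is trivial on $\fn$, its value on $q(\tau)/q(0)$ thus has all $p$-power roots, and so equals $1$. Hence $q(\tau)/q(0)$ maps $\Spf W(\kappa)[[\tau]]$ to $\hat T(\fn)$. The Kodaira--Spencer map is injective modulo $p$ and the dimensions agree, so this is an isomorphism.

\paragraph\label{Par:Lattices}
For each good $p$, fix one place $v_p\mid p$ and one factor $\fsl(\Lambda)$ of $\Lie\mathcal M_p$ that is active at $v_p$, where $\Lambda=\Z_p^n$. Replacing $\Lambda$ by its dual if necessary, the part of $\fn$ in this factor is
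\[
\{\phi\otimes x_0:\phi\in\Lambda^\vee,\ \phi(x_0)=0\}
\]
for a primitive vector $x_0\in\Lambda$.

Let $g_p\in\mathrm{GL}(V_p)$ act by the appropriate exterior power of $\operatorname{diag}(1,\dots,1,p)$ on the constituents involving this factor, and trivially on the others. Put
\[
\Sigma_p=\mathcal M_p(\Z_p)\,g_pT_pA.
\]
This finite set of lattices is stable under $\Gal(\qbar/K)$, and under $\pi_1(\Spec R[1/p])$ for every $v\mid p$. Its members correspond to the sublattices $\Lambda'\subset\Lambda$ of index $p$.

Call $L\in\Sigma_p$ \textit{special} at $v$ when $\fn_L\not\subseteq\fn$. Suppose that $x_0\in\Lambda'$. Choose $\phi$ with $\phi(x_0)=0$ that cuts out $\Lambda'$ modulo $p$. Then $p^{-1}\phi\otimes x_0$ preserves $\Lambda'$, so $L$ is special at $v_p$. The proportion of lattices special at $v_p$ is therefore at least
\[
\frac{p^{n-1}-1}{p^n-1}\ge\frac1{p+1}.
\]

\paragraph
Let $\mathcal S$ be a finite set of good primes and $\Sigma=\prod_{p\in\mathcal S}\Sigma_p$. Each $L\in\Sigma$ defines an isogenous abelian variety $A_L$. With a fixed multiple of the polarization, these are points $y_L$ of one moduli scheme of polarized abelian varieties of level $12$. We embed it in a projective space over $\Z[1/6]$.

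The points $y_L$ are distinct. Indeed, suppose that $aL=L'$ with $a\in\End^0(A)$. Both lattices are stable under $\End(A)\otimes\Z_p$, so they are homothetic on each isotypic component. They have the same volume there, so $L=L'$.

The Hecke correspondence gives formal immersions $\iota_L$ of $\mathcal L$ at $y_L$. By Lemmas~\ref{Lem:Transcendental} and~\ref{Lem:Interpolation}, there are arbitrarily large $T$, with $D/T$ arbitrarily small, and monomials $f_1,\dots,f_J$ of degree $D$, such that
\[
\Delta=\det\Bigl(\frac{\partial_z^a}{a!}(f_j\circ\iota_L)(0)\Bigr)_{(L,a),\,j}\ne0.
\]
Here $L\in\Sigma$, the multi-index $a$ takes the $r$ values with $|a|<T$, and $J=r|\Sigma|$.

Multiplying the homogeneous coordinates of $\iota_L$ by a unit $\chi$ multiplies $\Delta$ by $\chi(0)^{Dr}$. So $\Delta$ is a vector in the tensor product of the fibers of $\cO(Dr)$ at the $y_L$. The Galois group permutes the rows, so the norm $\|\Delta\|_v$ depends only on the place $v$ of $K$. Below, $C_\Sigma$ denotes constants that may depend on $\Sigma$, but not on $D$ or $T$.

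\begin{lemma}\label{Lem:Gain}
Let $v\mid p\in\mathcal S$, and let $\theta_v$ be the proportion of $\Sigma_p$ that is special at $v$. Then
\[
\frac1J\log\|\Delta\|_v\le C_\Sigma D-\frac{T-1}{d+1}\,\theta_v\log p.
\]
\end{lemma}

\begin{proof}
The set $\Sigma$ defines a finite \'etale cover of $\Spec R[1/p]$, to which the derivations $\partial_z$ extend. So $\Delta^2$ is the value at $z=0$ of a section of $\mathcal N^{2Dr}$, where $\mathcal N$ is the norm of the pullback of $\cO(1)$. The ring $R[1/p]$ is factorial, so $\mathcal N$ is trivial. An element of $R[1/p]$ is bounded at $0$ by its Gauss norm. At the cost of the term $C_\Sigma D$, we may therefore evaluate the determinant at the Gauss point, using the expansion of \ref{Par:Gauss}. Let $\cO$ be a finite extension of $W(\kappa)$ over which all the lattices are defined at $\tau=0$.

Consider one orbit $(1+\fn)L\subseteq\Sigma$. A point of $\hat T(\fn\cap\fn_L)$ has images $\zeta\in\hat T(\fn)$ and $\zeta'\in\hat T(\fn_L)$. By \cite[Theorem~2.1]{Kat81}, the quasi-isogeny at $\tau=0$ defined by $L$ deforms when the Serre--Tate parameters of its source and target are multiplied by $\zeta$ and $\zeta'$. Comparing degrees, we see that
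\[
\hat T(\fn\cap\fn_L)\to\hat T(\fn)
\]
is the component of the cover given by this orbit. Its map to the moduli scheme factors through $\hat T(\fn_L)$. After division by a power of a unit coordinate, each $f_j$ is thus an integral function on $\hat T(\fn_L)$.

Let $Q_L$ be the quotient of the ring of $\hat T(\fn\cap\fn_L)_\cO$ by $(\tau)^T$. It is free over $\cO$. Consider the map from $Q_L$ to the jets at the points of the orbit. It is block triangular for the $\tau$-adic filtration, and the diagonal blocks consist of values of integral functions. Its determinant therefore has absolute value at most $1$. This suffices when $L$ is not special.

Suppose that $L$ is special. Choose a basis $X_1,\dots,X_d$ of $\fn$ such that the $p^{b_i}X_i$ form a basis of $\fn_L$, with $b_1<0$. Let $q_i$ be the dual coordinates on $\hat T(\fn)$. The cover extracts roots of $q_2,\dots,q_d$ only. So $Q_L$ has a basis
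\[
\beta\,(q_1-1)^{a_1}(q_2-1)^{a_2}\cdots(q_d-1)^{a_d},\qquad|a|<T,
\]
where $\beta$ runs over monomials in these roots, one for each point of the orbit. Functions on $\hat T(\fn_L)$ depend on $q_1$ only through $q_1^p$. They lie in the span of the elements
\[
\beta\,(q_1^p-1)^{a_1}(q_2-1)^{a_2}\cdots(q_d-1)^{a_d},\qquad|a|<T.
\]
The transition matrix is triangular, with diagonal entries $p^{a_1}$. The average of $a_1$ over $|a|<T$ is $(T-1)/(d+1)$. Taking the product over all orbits gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Leaf}]
Let $\mathcal S_0$ consist of the archimedean places, the places dividing $6$, and those excluded in Lemma~\ref{Lem:Integral}. It does not depend on $\mathcal S$. If $v\notin\mathcal S_0$ divides no prime of $\mathcal S$, the Hecke cover is \'etale at $v$. The $\iota_L$ are then integral, and $\|\Delta\|_v\le1$.

For $v\in\mathcal S_0$ there is a polydisc in $\mathcal L$, independent of $\mathcal S$, over which all our Hecke covers split geometrically. This is clear if $v$ is archimedean. If $v$ is finite, use a smooth toroidal compactification of level $3$ or $4$, prime to $v$ \cite{FC90}. Covers defined by torsion of order prime to $v$ are tame along its boundary. Near the reduction of $x$ they are dominated by the extraction of roots, of order prime to $v$, of the boundary equations $t_i$. So they split where $|t_i/t_i(x)-1|<1$.

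On these polydiscs Cauchy's inequality gives
\[
\frac1J\log\|\Delta\|_v\le C_0T+C_\Sigma D+\log J,
\]
with $C_0$ independent of $\Sigma$. Combine this with Lemma~\ref{Lem:Gain}, the bound in \ref{Par:Lattices}, and the product formula. Divide by $T$, and let $T\to\infty$ with $D/T\to0$. We obtain
\[
\frac1{(d+1)[K:\Q]}\sum_{p\in\mathcal S}\frac{\log p}{p+1}\le C_0|\mathcal S_0|.
\]
Good primes have positive density, so this is false for large $\mathcal S$.
\end{proof}

\section{Absolutely Tate classes}\label{Sec:Proof}

Theorem~\ref{Thm:A} follows from Theorem~\ref{Thm:B} and Proposition~\ref{Prop:Types}(3).

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
Using a polarization, it is enough to treat a tensor $s\in\End(V_\dR)^{\otimes r}$ fixed by almost all $\varphi_v$. We may assume that $K$ is Galois over $\Q$ and that the $\fg_i$ are defined over $K$. Let $\fh\subseteq\fg_\dR$ be the annihilator of $s$, and $\fh_i\subseteq\fg_i$ its projections. The algebra $\fh$ is stable under almost all $\varphi_v$.

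\smallskip
\textit{Step 1: $\fh$ is reductive and contains $\ft_v$ and $\mu_v$.}
Choose a splitting of the Hodge filtration. For almost all $v$, the operator $\varphi_v$ is an integral automorphism composed with multiplication by $p^k$ in degree $k$. As $\varphi_v(s)$ is integral, the components of $s$ of negative degree vanish modulo almost all $v$. Hence $s\in\Fil^0$. By \ref{Par:Generic}, both $\ft_v$ and $\mu_v$ annihilate $s$ for almost all generic $v$.

Let $\mathfrak r$ be the Lie algebra of the unipotent radical of the stabilizer of $s$. By Lemma~\ref{Lem:Bost}, the subspace $\mathfrak rV_\dR$ has a $\fg$-stable complement. Since $\mathfrak r$ acts nilpotently, this forces $\mathfrak r=0$.

\smallskip
\textit{Step 2: $\fm_{v,i}\subseteq\fh_i$ for active $i$ and almost all generic $v$.}
We work over $\C_p$. Let $W$ be a constituent involving $i$. Its weights under $\ft_v$ have multiplicity one by Proposition~\ref{Prop:Types}. So every $\ft_v$-stable subspace is a sum of eigenspaces of $\varphi_v$.

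Suppose first that $\fm_{v,i}=\fg_i$. We claim that $W$ is irreducible under $\fh$. Otherwise $W=U\oplus U'$, with nonzero $\fh$-stable summands defined over $\qbar$. They are stable under $\mu_v$, so $\bar W=\bar U\oplus\bar U'$. But Proposition~\ref{Prop:Slope} with $\bar U_0=\bar U$ gives $\bar U=\bar W$, and likewise $\bar U'=\bar W$. This is absurd, as $\bar W\ne0$.

Thus $\fh_i$ is irreducible on $W_i$, and it has maximal rank because it contains the image of $\ft_v$. By the theorem of Borel and de Siebenthal, a proper reductive subalgebra of maximal rank centralizes a non-central element of the group. So $\fh_i=\fg_i$.

Now suppose that $\fm_{v,i}=\fsl(\Lambda)$ is of exterior type. The intersection $\mathfrak l=\fh_i\cap\fm_{v,i}$ contains a Cartan subalgebra of $\fm_{v,i}$ and the component of $\mu_v$. Let $X_\alpha\in\mathfrak l$ be a root vector, with triple $(X_\alpha,H_\alpha,X_{-\alpha})$ in $\fm_{v,i}$. Let $Y$ be the component of $X_{-\alpha}$ in an $\fh_i$-stable complement of $\fh_i$ in $\fg_i$. Then $[X_\alpha,Y]=0$ and $[H_\alpha,Y]=-2Y$, so $Y=0$. The roots of $\mathfrak l$ are therefore symmetric, and $\mathfrak l$ is a Levi subalgebra of $\fsl(\Lambda)$.

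If $\mathfrak l$ is proper, it preserves a nontrivial decomposition $\Lambda=\Lambda'\oplus\Lambda''$. We may assume that the one-dimensional eigenspace of $\mu_v$ lies in $\Lambda'$. Writing $W=W_i\otimes W'$, we get
\[
W=\bigoplus_aU_a,\qquad U_a=\textstyle\bigwedge^a\Lambda'\otimes\bigwedge^{j-a}\Lambda''\otimes W'.
\]
There are at least two nonzero summands, each stable under $\ft_v$ and $\mu_v$. The ratios $\dim\bar U_a/\dim U_a$ are either all of the form $a/\dim\Lambda'$ or all of the form $1-a/\dim\Lambda'$. They are distinct, so one of them is less than $\dim\bar W/\dim W$. This contradicts Proposition~\ref{Prop:Slope} with $\bar U_0=0$. Hence $\mathfrak l=\fm_{v,i}$.

\smallskip
\textit{Step 3: $\fh_i=\fg_i$ for all $i$.}
Fix a $\Q$-simple factor of $\fg$. By Chebotarev's theorem, the semilinear operators $\varphi_v$ permute its ideals $\fg_i$ transitively. So if $\fh_i\ne\fg_i$ for one of them, this holds for all. By Step 2 and Proposition~\ref{Prop:Types}(2), each active one is then of exterior type, with $\fh_i=\fm_{v,i}$.

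Deligne's construction \cite[2.3.10]{Del79} gives an abelian variety $A'$ whose adjoint Mumford--Tate datum is this factor, and whose constituents each involve at most one index. It is defined over $\qbar$. The identification of the two Lie algebras is a Hodge class on a power of $A\times A'$. So it respects the Galois actions and the operators $\varphi_v$. The sum of these $\fh_i$ now contradicts Proposition~\ref{Prop:Leaf} for $A'$.

\smallskip
\textit{Step 4: conclusion.}
Suppose that $\fh$ does not surject onto $\fg_i\oplus\fg_{i'}$ for some $i\ne i'$. Its image is then the graph of an isomorphism. By Proposition~\ref{Prop:Types}, the image of $\ft_v$ is a Cartan subalgebra of $\fm_{v,i}\oplus\fm_{v,i'}$, which lies in no graph. So $\fh$ surjects onto every pair, and hence contains the derived algebra of $\fg_\dR$. It surjects onto $\fg_\dR^{\mathrm{ab}}$ because $\ft_v$ does. Thus $\fh=\fg_\dR$.

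It follows that $s=\sum c_ks_k$, where the $s_k$ are the de Rham components of a basis of the Hodge tensors and $c_k\in K$. The $s_k$ are absolutely Tate, so each $c_k$ is fixed by almost all Frobenius elements of $\Gal(K/\Q)$. Hence $c_k\in\Q$.
\end{proof}

\begin{remark}\label{Rem:Spin}
For an index of spin type, the subalgebra $\mathfrak l$ of Step 2 could be the sum of a smaller orthogonal algebra and a torus. The spin representation then breaks into summands with equal Hodge ratios, and Proposition~\ref{Prop:Slope} gives no contradiction. Without the inclusion $\fm_{v,i}\subseteq\fh_i$, the lattices of \ref{Par:Lattices} need not be stable under both the Galois group and the monodromy of the leaf. A counterexample to Ogus's conjecture for abelian varieties over number fields would thus have to be a counterexample of spin type to the Mumford--Tate conjecture.
\end{remark}

\end{document}
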